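\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\lrt}{\longrightarrow}
\newcommand{\SC}{\mathscr{C}}
\newcommand{\SI}{\mathscr{I}}
\newcommand{\SJ}{\mathscr{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
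\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness of cluster tilting subcategories]{Finiteness of Cluster Tilting Subcategories over Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete Cohen--Macaulay isolated singularity of dimension $d\geq 3$ over the complex numbers. We prove that every $(d-1)$-cluster tilting subcategory of maximal Cohen--Macaulay $R$-modules has only finitely many indecomposable objects. This answers Iyama's finiteness question in the case that corresponds to noncommutative crepant resolutions. No grading is assumed, and $R$ need not be Gorenstein. For Gorenstein singularities of dimension three and four it follows that all $n$-cluster tilting subcategories with $n\geq 2$ are finite. The proof shows that cluster tilting approximations exist in algebraic families, and then applies this to the structure sheaf of a resolution of singularities. As a consequence, all higher ideal cotorsion pairs in these subcategories are complete.
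\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Auslander's correspondence \cite{Au1} encodes a module category with finitely many indecomposable objects in a single ring, the endomorphism ring of an additive generator. Iyama \cite{I1,I2} extended it by replacing the whole category with an $n$-cluster tilting subcategory. His theory has two main settings: modules over finite dimensional algebras, and Cohen--Macaulay modules over isolated singularities. For a singularity of dimension $d$ the distinguished value is $n=d-1$. In this case the endomorphism ring of an additive generator is a noncommutative crepant resolution in the sense of Van den Bergh \cite{VdB}.

The definition of an $n$-cluster tilting subcategory does not require an additive generator. Neither does the theory built on it, which includes Jasso's $n$-exact categories \cite{Ja} and the higher ideal approximation theory of Asadollahi and Sadeghi \cite{AS}. For $n=1$ this is a real gain in generality, since most rings have infinite representation type. For $n\geq 2$ it is a basic question, going back to Iyama, whether an additive generator exists automatically. For finite dimensional algebras the question is discussed in \cite[\S 2.5]{I3} and \cite{EN}. It is not a formal matter: infinite $2$-cluster tilting subcategories occur in Hom-finite $2$-Calabi--Yau categories \cite{HJ}, and among graded Cohen--Macaulay modules over a non-isolated singularity \cite{ACFGS}.

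The aim of this paper is to answer the question for isolated singularities, at the distinguished value of $n$. We prove the following as Theorem \ref{main}.

\medskip
\noindent\textit{Let $k$ be an uncountable algebraically closed field of characteristic zero. Let $R$ be a complete Cohen--Macaulay local $k$-algebra of dimension $d\geq 3$, with residue field $k$ and an isolated singularity. Then every $(d-1)$-cluster tilting subcategory of $\CM R$ has an additive generator.}
\medskip

So every such subcategory comes from a noncommutative crepant resolution, and the known existence and non-existence theorems for cluster tilting modules hold for subcategories as well. The bound $d\geq 3$ is sharp: for $d=2$ the subcategory is $\CM R$ itself, which is usually of infinite type. As far as we know, the theorem is new already for three-dimensional hypersurfaces. We do not treat finite dimensional algebras. Other values of $n$ are covered only as in Corollary \ref{gor}.

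The proof has two parts. The first belongs to approximation theory. A cluster tilting subcategory $\SC$ approximates single modules by definition, and we show that it also approximates algebraic families of modules. The second part is geometric. Let $Y$ be a resolution of singularities of $R$, and view its structure sheaf as a family of $R$-modules. A finite part of a resolution of this family by $\SC$ involves only finitely many indecomposable objects. If $\SC$ contained any other one, we would obtain a class in $H^{d-1}(Y,\CO_Y)$ that is nonzero on the punctured spectrum of $R$. A trace argument shows that no such class exists.

The paper is organized as follows. Section \ref{Prelim} recalls what we need about Cohen--Macaulay modules. Section \ref{Rigid} shows that there are finitely many rigid modules of each rank. This is a local version of a theorem of Dao and Shipman \cite{DS} on graded modules, proved by the usual open orbit method. Section \ref{Cover} reduces the problem to Gorenstein rings. The use of canonical covers for this purpose follows Dao, Iyama, Takahashi and Wemyss \cite{DITW}.

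Section \ref{Families} constructs approximations in families. The idea of passing from all closed points to the generic point over an uncountable field is borrowed from the work of Bloch and Srinivas \cite{BS} on algebraic cycles.

Section \ref{Traces} proves the vanishing statement on $Y$. It is an analogue, for subcategories that may be infinite, of theorems of Stafford and Van den Bergh \cite{SV} and of Dao, Iyama, Takahashi and Vial \cite{DITV}, which deduce rational singularities from noncommutative resolutions. Those theorems start from a single module, so they cannot be used here. The last section proves the main theorem and applies it to the ideal cotorsion pairs of \cite{AS}.

\section{Cohen--Macaulay modules}\label{Prelim}
This section fixes notation and records two standard lemmas. For background we refer to \cite{Yo,LW}.

\begin{setup}\label{setup}
Throughout, $k$ is an uncountable algebraically closed field of characteristic zero, and $(R,\fm)$ is a complete Cohen--Macaulay local $k$-algebra with residue field $k$ and dimension $d\geq 3$. We assume that $U=\Spec R\setminus\{\fm\}$ is regular, so $R$ is a normal domain. The canonical module is denoted by $\omega$, and the exact category of maximal Cohen--Macaulay modules by $\CM R$. Unless stated otherwise,
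\[ n=d-1\geq 2 .\]
\end{setup}

Modules in $\CM R$ are reflexive and are locally free on $U$. Hence $\Ext^i_R(X,N)$ has finite length for $X\in\CM R$, $N$ finitely generated and $i>0$. We write $X_U$ for the sheaf on $U$ defined by $X$. Homomorphisms between reflexive modules can be computed on $U$.

\begin{definition}
A full subcategory $\SC$ of $\CM R$ is \emph{$n$-cluster tilting} if it is functorially finite and
\begin{align*}
\SC&=\{X\in\CM R : \Ext^i_R(\SC,X)=0 \text{ for } 1\leq i\leq n-1\}\\
   &=\{X\in\CM R : \Ext^i_R(X,\SC)=0 \text{ for } 1\leq i\leq n-1\}.
\end{align*}
An \emph{additive generator} of $\SC$ is a module $M$ with $\SC=\add M$. By the Krull--Schmidt theorem, one exists exactly when $\SC$ has finitely many indecomposable objects up to isomorphism.
\end{definition}

Such a subcategory contains $R$ and $\omega$. So its right approximations are surjective, and its left approximations are injective with cokernel in $\CM R$. The \emph{admissible $n$-exact sequences} of $\SC$ are the exact sequences $0\to Z^0\to\cdots\to Z^{n+1}\to 0$ with all terms in $\SC$. From now on $\SC$ is an $n$-cluster tilting subcategory of $\CM R$.

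\begin{lemma}\label{compare}
Let $X,Z\in\CM R$. The restriction map
\[\Ext^i_R(X,Z)\lrt H^i(U,\sHom(X_U,Z_U))\]
is bijective for $i\leq d-2$ and injective for $i=d-1$. In particular, $\Hom_R(X,Z)\in\CM R$ if and only if $\Ext^i_R(X,Z)=0$ for $1\leq i\leq n-1$.
\end{lemma}

\begin{proof}
Apply $\mathbf{R}\Hom_R(X,-)$ to the triangle $\mathbf{R}\Gamma_\fm Z\to Z\to\mathbf{R}\Gamma(U,Z_U)$, whose first term has cohomology only in degree $d$. This gives the first claim. For the second, note that $H=\Hom_R(X,Z)$ has depth at least two, and that $H^i(U,H_U)=H^{i+1}_\fm(H)$ for $i\geq1$.
\end{proof}

\begin{lemma}\label{res}
Every finitely generated $R$-module $N$ has a right $\SC$-approximation. Put $N_0=N$, and let $0\to N_{i+1}\to X_i\to N_i\to 0$ be exact sequences in which $X_i\to N_i$ is a right $\SC$-approximation. Then $N_d\in\SC$. If $N\in\CM R$, then $N_{n-1}\in\SC$.
\end{lemma}

\begin{proof}
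To approximate $N$, compose a maximal Cohen--Macaulay approximation \cite{AB} with a right $\SC$-approximation of its source. The long exact sequences give $\Ext^1_R(\SC,N_{i+1})=0$ and
\[\Ext^{j+1}_R(Z,N_{i+1})\cong\Ext^j_R(Z,N_i)\qquad (Z\in\SC,\ 1\leq j\leq n-2).\]
Thus $\Ext^j_R(\SC,N_i)=0$ for $1\leq j\leq\min(i,n-1)$. By the depth lemma, $N_i\in\CM R$ if $i\geq d$ or if $N\in\CM R$.
\end{proof}

\section{Rigid modules}\label{Rigid}
A module $X$ is \emph{rigid} if $\Ext^1_R(X,X)=0$. All objects of $\SC$ are rigid, because $n\geq2$. The purpose of this section is to deduce that $\SC$ is countable.

For a sequence $\bx=x_1,\dots,x_d$ we write $\bx^c$ for $x_1^c,\dots,x_d^c$. Under Setup \ref{setup} there is a system of parameters $\bx$ of $R$ with the following properties; see \cite[Chapter 6]{Yo} or \cite[Chapter 15]{LW}.
\begin{itemize}
\item[$(a)$] $\bx$ annihilates $\Ext^i_R(X,N)$ for all $X\in\CM R$, all finitely generated $N$ and all $i\geq1$.
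\item[$(b)$] If $X,Z\in\CM R$ and $X/\bx^2X\cong Z/\bx^2Z$, then $X\cong Z$.
\end{itemize}

\begin{lemma}\label{koszul}
If $X\in\CM R$ is rigid, then the natural map
\[\Ext^1_R(X,X/\bx^{d+2}X)\lrt\Ext^1_R(X,X/\bx^2X)\]
is zero.
\end{lemma}

\begin{proof}
Let $K(c)$ be the Koszul complex on $\bx^c$, so that $X\otimes K(c)$ is quasi-isomorphic to $X/\bx^cX$. Let $\Phi_p(c)\subseteq\Ext^1_R(X,X/\bx^cX)$ be the image of $\Ext^1_R(X,X\otimes K(c)_{\leq p})$, where $K(c)_{\leq p}$ is the subcomplex in homological degrees at most $p$. Then $\Phi_d(c)$ is the whole group, and $\Phi_0(c)=0$ by rigidity.

The transition map $K(c+1)\to K(c)$ has entries in $(\bx)$ in each degree $p\geq1$. By $(a)$ it induces zero on $\Ext^{p+1}_R(X,X\otimes K(c+1)_p)$. Hence it maps $\Phi_p(c+1)$ into $\Phi_{p-1}(c)$. Apply this $d$ times.
\end{proof}

\begin{proposition}\label{countable}
There are only finitely many isomorphism classes of rigid modules of a given rank in $\CM R$. In particular, $\SC$ has countably many isomorphism classes of objects.
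\end{proposition}

\begin{proof}
Put $S=k[[\bx]]$. The modules in question are free over $S$ of a fixed rank $m$. Let $V_c$ be the scheme of $S$-algebra homomorphisms from $R$ to the ring of $m\times m$ matrices over $S/(\bx^c)$. It is of finite type over $k$. The connected group $G_c=\mathrm{GL}_m(S/(\bx^c))$ acts on it, and the orbits are isomorphism classes of $R$-modules. Let $p:V_{d+2}\to V_2$ be the reduction map, and let $\Sigma\subseteq V_{d+2}(k)$ consist of the points isomorphic to $X/\bx^{d+2}X$ with $X\in\CM R$ rigid. By $(b)$ it suffices to show that $p(\Sigma)$ meets only finitely many orbits.

The tangent space of $V_c$ at $X/\bx^cX$ is the space of $S$-linear derivations $R\to\Hom_S(X,X/\bx^cX)$, and the inner derivations are tangent to the orbit. Since $X$ is free over $S$, derivations modulo inner derivations form the group $\Ext^1_R(X,X/\bx^cX)$. By Lemma \ref{koszul}, the differential of $p$ at any $z\in\Sigma$ takes values in the tangent space of the orbit $G_2\cdot p(z)$.

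Suppose that the claim fails. Choose a closed $G_{d+2}$-stable subset $W\subseteq V_{d+2}$ that is minimal such that $p(\Sigma\cap W)$ meets infinitely many orbits. It is irreducible, because its components are stable. Let $W'$ be the closure of $p(W)$, and give $W$ and $W'$ their reduced structures. By generic smoothness, the differential of $W\to W'$ has rank $\dim W'$ on a nonempty stable open subset $W^\circ$. For $z\in\Sigma\cap W^\circ$, the orbit $G_2\cdot p(z)$ is therefore dense in $W'$. There is at most one dense orbit. So $p(\Sigma\cap(W\setminus W^\circ))$ meets infinitely many orbits, contrary to minimality.
\end{proof}

\section{Canonical covers}\label{Cover}
In this section we reduce the main theorem to the Gorenstein case. For a reflexive module $X$ put $\nu X=(X\otimes_R\omega)^{**}$ and $\nu^{-1}X=\Hom_R(\omega,X)$. These are mutually inverse operations on reflexive modules.

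\begin{lemma}\label{nu}
The subcategory $\SC$ is closed under $\nu$ and $\nu^{-1}$. The class of $\omega$ in the divisor class group of $R$ has finite order.
\end{lemma}

\begin{proof}
Let $X,Z\in\SC$. The modules $\Hom_R(Z,\nu X)$ and $\Hom_R(\Hom_R(X,Z),\omega)$ are reflexive and agree on $U$, so they are isomorphic. The second lies in $\CM R$ by Lemma \ref{compare}. Taking $Z=R$ shows that $\nu X\in\CM R$, and then Lemma \ref{compare} gives $\nu X\in\SC$. The same argument applied to $\Hom_R(Z,\nu^{-1}X)\cong\Hom_R(\nu Z,X)$ gives $\nu^{-1}X\in\SC$.

The modules $\nu^jR$, $j\in\mathbb{Z}$, are thus rigid of rank one. By Proposition \ref{countable}, two of them are isomorphic.
\end{proof}

\begin{construction}\label{cover}
Let $e$ be the order of $\omega$. An isomorphism $\nu^eR\cong R$ makes
\[R'=\bigoplus_{j=0}^{e-1}\nu^jR\]
into a finite $R$-algebra, the canonical cover of $R$. It is local with residue field $k$, since $\nu^jR$ is not free for $0<j<e$. It is Cohen--Macaulay by Lemma \ref{nu}, and it is Gorenstein because $\Hom_R(R',\omega)\cong R'$. The induced map $q:U'\to U$ of punctured spectra is finite \'etale. Hence $R'$ again satisfies Setup \ref{setup}.

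Let $\SC'$ consist of the modules in $\CM R'$ that belong to $\SC$ as $R$-modules.
\end{construction}

\begin{proposition}\label{reduce}
The subcategory $\SC'$ is $n$-cluster tilting in $\CM R'$. If it has an additive generator, then so does $\SC$.
\end{proposition}

\begin{proof}
For $Z\in\CM R$ put $IZ=\Gamma(U',q^*Z_U)$. As an $R$-module, $IZ=\bigoplus_{j=0}^{e-1}\nu^jZ$. So $I\SC\subseteq\SC'$ by Lemma \ref{nu}. Since $q$ is finite \'etale, $q^*$ is both left and right adjoint to $q_*$, and every vector bundle $E$ on $U'$ is a direct summand of $q^*q_*E$. Consequently, every $X'\in\CM R'$ is a direct summand of $IX'$, and
\begin{equation}\label{adj}
\Hom_{R'}(IZ,X')\cong\Hom_R(Z,X'),\qquad \Hom_{R'}(X',IZ)\cong\Hom_R(X',Z).
\end{equation}
In particular, $\SC'=\add I\SC$. Both orthogonality conditions for $\SC'$ now follow from \eqref{adj} and Lemma \ref{compare}, applied over $R$ and over $R'$.

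Let $Z\to X'$ be a right $\SC$-approximation. By the second adjunction, $IZ\to IX'$ is a right $\SC'$-approximation. Composing with a split epimorphism $IX'\to X'$ gives one for $X'$. Left approximations are obtained dually from the first adjunction.

Finally, every $Z\in\SC$ is an $R$-module summand of $IZ$. So an additive generator of $\SC'$ is also one of $\SC$.
\end{proof}

\section{Approximations in families}\label{Families}
The main result of this section says that $\SC$ remains contravariantly finite when polynomial coefficients are allowed.

\begin{setup}
In this section $R$ is Gorenstein and $A=k[t_1,\dots,t_r]$, where $r\geq0$. We put $R_A=R\otimes_kA$, and $X_A=X\otimes_kA$ for $X\in\CM R$. For an $R_A$-module $N$ and $a\in k^r$ we put $N(a)=N/(t_1-a_1,\dots,t_r-a_r)N$.
\end{setup}

The ring $R_A$ is Gorenstein of finite Krull dimension, and it is regular away from $V(\fm)$. A maximal Cohen--Macaulay $R_A$-module $N$ is an arbitrarily high syzygy. So it is flat over $A$, and $N(a)\in\CM R$ for every $a$. By \cite{AB}, every finitely generated $R_A$-module $N$ fits into exact sequences of finitely generated $R_A$-modules
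\begin{equation}\label{AB}
0\to Q\to G\to N\to0,\qquad 0\to N\to Q'\to G'\to0,
\end{equation}
where $G,G'$ are maximal Cohen--Macaulay and $Q,Q'$ have finite projective dimension. For $Z\in\CM R$ we have $\Ext^i_R(Z,-)=\Ext^i_{R_A}(Z_A,-)$. For $i>0$ this functor vanishes on $Q$ and $Q'$.

\begin{notation}
We consider $k$-linear functors $\SC^{\mathrm{op}}\to\Mod A$. An $R_A$-module $N$ defines such functors
\[h_N=\Hom_R(-,N),\qquad e^i_N=\Ext^i_R(-,N).\]
By Yoneda's lemma, $h_{X_A}=\Hom_R(-,X)\otimes_kA$ is projective for $X\in\SC$. A functor is \emph{finitely generated} if it is a quotient of some $h_{X_A}$ with $X\in\SC$. It is \emph{finitely presented} if it is the cokernel of a morphism between two functors of this form.
\end{notation}

\begin{lemma}\label{basechange}
Let $Z\in\CM R$, and let $N$ be a maximal Cohen--Macaulay $R_A$-module. Then $\Hom_R(Z,N)\to\Hom_R(Z,N(a))$ is surjective for all $a$ in a nonempty Zariski open subset of $k^r$.
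\end{lemma}

\begin{proof}
For $j>0$, the $R_A$-module $\Ext^j_R(Z,N)$ is finitely generated and is killed by a power of $\fm$. So it is finitely generated over $A$. Choose $0\neq g\in A$ such that $\Ext^j_R(Z,N)_g$ is free over $A_g$ for $1\leq j\leq r$.

Let $g(a)\neq0$, and put $\mathfrak{a}_s=(t_1-a_1,\dots,t_s-a_s)$. We claim that
\[\Ext^j_R(Z,N_g/\mathfrak{a}_sN_g)=\Ext^j_R(Z,N_g)\otimes_AA/\mathfrak{a}_s\qquad(0\leq j\leq r-s).\]
If this holds for $s<r$, then $t_{s+1}-a_{s+1}$ acts injectively on $N_g/\mathfrak{a}_sN_g$ and on these groups for $1\leq j\leq r-s$. The long exact sequence then gives the claim for $s+1$. The case $s=r$, $j=0$ proves the lemma, since $g$ acts on $N(a)$ by a nonzero scalar.
\end{proof}

The next lemma is the only place where we use that $k$ is uncountable.

\begin{lemma}\label{generic}
Let $N$ be a maximal Cohen--Macaulay $R_A$-module. There are exact sequences
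\[0\to N_{i+1}\to (X_i)_A\to N_i\to0\qquad(0\leq i\leq n-1),\]
with $N_0=N$ and $X_i\in\SC$, and there is $0\neq f\in A$ such that multiplication by $f$ on $N_n$ factors through a free $R_A$-module.
\end{lemma}

\begin{proof}
Call a subset of $k^r$ \emph{large} if it is not contained in a countable union of proper closed subsets. The set $\Sigma_0=k^r$ is large. A large set stays large when it is intersected with a nonempty open set. If a countable union is large, then so is one of its members.

Let $i\leq n-2$, and suppose that $N_i$ and a large set $\Sigma_i$ have been constructed. For each $a\in\Sigma_i$ choose a right $\SC$-approximation $Z_a\to N_i(a)$. By Proposition \ref{countable} and Lemma \ref{basechange}, there are $Z\in\SC$ and a large subset $\Sigma_{i+1}\subseteq\Sigma_i$ on which $Z_a\cong Z$ and $\Hom_R(Z,N_i)\to\Hom_R(Z,N_i(a))$ is surjective. A finite generating set of the $R_A$-module $\Hom_R(Z\oplus R,N_i)$ defines a surjection $(X_i)_A\to N_i$, where $X_i$ is a direct sum of copies of $Z\oplus R$. For $a\in\Sigma_{i+1}$, every map $Z\to N_i(a)$ factors through $X_i\to N_i(a)$. So the latter map is a right $\SC$-approximation. The kernel $N_{i+1}$ is maximal Cohen--Macaulay, and by flatness the sequence remains exact at each $a$.

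By Lemma \ref{res}, $N_{n-1}(a)\in\SC$ for all $a\in\Sigma_{n-1}$. Using Proposition \ref{countable} and Lemma \ref{basechange} once more, we find a point $a$, an object $Z\in\SC$ and a map $Z_A\to N_{n-1}$ that is an isomorphism at $a$. Add a free summand to obtain a surjection $(X_{n-1})_A\to N_{n-1}$, and let $N_n$ be its kernel. Then $N_n(a)$ is free over $R$. As $N_n$ is flat over $A$, it is free at the maximal ideal $(\fm,t_1-a_1,\dots,t_r-a_r)$.

Choose an exact sequence $0\to L\to P\to N_n\to0$ with $P$ finitely generated free. The module $\Ext^1_{R_A}(N_n,L)$ is supported in $V(\fm)$, so it is finitely generated over $A$. Its support over $A$ does not contain $a$. Hence some $0\neq f\in A$ annihilates it, and multiplication by $f$ on $N_n$ lifts to $P$.
\end{proof}

\begin{theorem}\label{coherent}
For every finitely generated $R_A$-module $N$ and every $i\geq0$, the functor $e^i_N$ is finitely presented. The finitely presented functors are closed under kernels, cokernels and extensions.
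\end{theorem}

\begin{proof}
It is enough to prove that $h_N$ is finitely generated for all $N$. Indeed, the kernel of any morphism $h_{X_A}\to h_N$ has the form $h_K$ with $K$ a finitely generated $R_A$-module. So each $h_N$ is then finitely presented, and the closure properties follow in the usual way. Moreover, \eqref{AB} shows that $e^1_N$ is the cokernel of $h_{Q'}\to h_{G'}$, and that $e^{i+1}_N\cong e^i_{G'}$ for $i\geq1$.

We use induction on $r$. The case $r=0$ is Lemma \ref{res}. Let $r\geq1$. Since $h_G\to h_N$ is surjective in \eqref{AB}, we may assume that $N$ is maximal Cohen--Macaulay. Take the sequences and the element $f$ of Lemma \ref{generic}.

For $X\in\SC$ we have $e^j_{X_A}=\Ext^j_R(-,X)\otimes_kA$. This vanishes for $1\leq j\leq n-1$, and its values are free over $A$ for $j=n$. Dimension shifting gives
\[\operatorname{Coker}\bigl(h_{(X_0)_A}\to h_N\bigr)\cong e^1_{N_1}\cong\cdots\cong e^{n-1}_{N_{n-1}}\cong\operatorname{Ker}\bigl(e^n_{N_n}\to e^n_{(X_{n-1})_A}\bigr).\]
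The functor $e^n_{N_n}$ is annihilated by $f$, while the target of the last map has torsion-free values. So the kernel is all of $e^n_{N_n}$. The exact sequence
\[0\lrt N_n\overset{f}{\lrt}N_n\lrt N_n/fN_n\lrt0\]
shows that $e^n_{N_n}$ is a quotient of $e^{n-1}_{N_n/fN_n}$.

After a linear change of variables and a rescaling, $f$ is monic in $t_r$. Then $N_n/fN_n$ is finitely generated over $R[t_1,\dots,t_{r-1}]$. By induction, $e^{n-1}_{N_n/fN_n}$ is finitely generated with coefficients in $k[t_1,\dots,t_{r-1}]$, and therefore also with coefficients in $A$. Thus the cokernel above is finitely generated, and so is $h_N$.
\end{proof}

\begin{corollary}\label{test}
Let $B$ be a finitely generated commutative $R$-algebra. There is $M\in\SC$ with the following property: if $Z^\bullet$ is an admissible $n$-exact sequence and $\Hom_R(Z^\bullet,M)$ is acyclic, then $\Hom_R(Z^\bullet,B)$ is acyclic.
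\end{corollary}

\begin{proof}
Write $B$ as a quotient of $R_A$ for a suitable $r$. Theorem \ref{coherent} gives exact sequences
\[0\to h_{K_{i+1}}\to h_{(X_i)_A}\to h_{K_i}\to0\qquad(0\leq i\leq n+1),\]
with $K_0=B$ and $X_i\in\SC$. Put $M=\bigoplus_i X_i$. If $\Hom_R(Z^\bullet,M)$ is acyclic, then so are the complexes $h_{(X_i)_A}(Z^\bullet)$. Hence
\[H^p(h_B(Z^\bullet))\cong H^{p+n+2}(h_{K_{n+2}}(Z^\bullet))\]
for all $p$. Both complexes lie in the same $n+2$ consecutive degrees, so these groups vanish.
\end{proof}

\section{Traces}\label{Traces}
We now apply Theorem \ref{coherent} to a resolution of singularities.

\begin{setup}\label{resolution}
In this section $R$ is Gorenstein. By \cite{Hi} there is a projective birational morphism $\pi:Y\to\Spec R$, with $Y$ regular, that is an isomorphism over $U$. We regard $U$ as an open subset of $Y$. For $Z\in\SC$ put
\[F(Z)=\sHom_Y(\pi^*Z,\CO_Y).\]
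This is a contravariant functor from $\SC$ to coherent sheaves on $Y$. On an affine open subset $\Spec B$, the sections of $F(Z)$ are $\Hom_R(Z,B)$. On $U$ it is the dual of $Z_U$, and $F(R)=\CO_Y$.
\end{setup}

Recall that a bounded complex $E$ of vector bundles on a scheme $V$ has trace maps
\[\tr:\Ext^i_V(E,E)\lrt H^i(V,\CO_V);\]
see \cite[\S 10.1]{HL}. They are induced by the chain map $\sHom^\bullet(E,E)\to\CO_V$ that takes alternating sums of traces in degree zero and vanishes in all other degrees. They are invariant under isomorphisms in the derived category, they commute with restriction to open subsets, and they are the identity for $E=\CO_V$. Since $Y$ is regular and has an ample line bundle, traces are defined for all coherent sheaves on $Y$.

\begin{lemma}\label{cohomology}
For each $i$, the functor $Z\mapsto H^i(Y,F(Z))$ on $\SC$ is finitely presented, with coefficients in $k$.
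\end{lemma}

\begin{proof}
Embed $Y$ in $\PP^r_R$, and put $A=k[t_0,\dots,t_r]$. For a finitely generated graded $R_A$-module $N$, let $F_N(Z)$ be the sheaf on $\PP^r_R$ associated with the graded module $\Hom_R(Z,N)$. Put $T^i_N(Z)=H^i(\PP^r_R,F_N(Z))$. If $N$ is the homogeneous coordinate ring of $Y$, then $F_N=F$. We show by descending induction on $i$ that $T^i_N$ is finitely presented for every $N$. It is zero for $i>r$.

By Theorem \ref{coherent}, $h_N$ is generated by one map $X\to N$ with $X\in\SC$. Taking its homogeneous components, we obtain a graded map $P\to N$ such that $h_P\to h_N$ is surjective, where $P$ is a finite direct sum of modules $X_A(-s)$. If $K$ is its kernel, then $0\to F_K\to F_P\to F_N\to0$ is exact. So we have an exact sequence of functors
\[T^i_K\lrt T^i_P\lrt T^i_N\lrt T^{i+1}_K\lrt T^{i+1}_P .\]
The functors $T^j_P$ are representable, because
\[T^j_{X_A(-s)}(Z)=\Hom_R(Z,X)\otimes_kH^j(\PP^r_k,\CO(-s)).\]
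By induction, the kernel of the last map is finitely presented. Hence $T^i_N$ is finitely generated. This holds for every $N$, and in particular for $K$. So the cokernel of the first map is finitely presented, and therefore so is $T^i_N$.
\end{proof}

\begin{proposition}\label{vanish}
The restriction map $H^n(Y,\CO_Y)\to H^n(U,\CO_U)$ is zero.
\end{proposition}

\begin{proof}
Let $\Mod\SC$ be the category of $k$-linear functors $\SC^{\mathrm{op}}\to\Mod k$. The Yoneda embedding identifies the homotopy category $K^b(\SC)$ with a full triangulated subcategory of $D(\Mod\SC)$. A finitely presented functor is the cokernel of a map $h_{X_1}\to h_{X_0}$. Applying Lemma \ref{res} to the kernel of $X_1\to X_0$, we see that it has a finite resolution by representable functors. So, up to isomorphism, $K^b(\SC)$ contains every bounded complex with finitely presented cohomology.

Fix a finite affine open cover $\mathfrak{V}$ of $Y$, and consider the bounded complex of functors given by the ordered \v{C}ech complexes
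\[C^\bullet(Z)=\check{C}^\bullet(\mathfrak{V},F(Z)).\]
By Lemma \ref{cohomology}, there are a bounded complex $P^\bullet$ in $\SC$ and an isomorphism $C^\bullet\cong\Hom_R(-,P^\bullet)$ in $D(\Mod\SC)$.

Let $\eta\in H^n(Y,\CO_Y)$. Cup product with a \v{C}ech cocycle representing $\eta$ is natural in $Z$, so it defines a morphism $C^\bullet\to C^\bullet[n]$. By the full faithfulness above, this morphism corresponds to a chain map
\[\varphi:P^\bullet\lrt P^\bullet[n].\]

Evaluation at $Z=R$ is an exact functor $\Mod\SC\to\Mod R$. It identifies $P^\bullet$ with $\mathbf{R}\Gamma(Y,\CO_Y)$ in the derived category of $R$, and $\varphi$ with multiplication by $\eta$, up to sign. Restrict to $U$, where $\pi$ is an isomorphism. Then $P^\bullet_U$ is a bounded complex of vector bundles isomorphic to $\CO_U$ in the derived category, and $\varphi_U$ corresponds to $\pm\eta|_U$. Hence
\[\tr(\varphi_U)=\pm\eta|_U .\]
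On the other hand, $\varphi_U$ is represented by a global cocycle of $\sHom^\bullet(P^\bullet_U,P^\bullet_U)$ of degree $n\neq0$, and the trace chain map vanishes in that degree. So $\eta|_U=0$.
\end{proof}

Together with local duality, the proposition shows that $F$ detects nonzero $n$-extensions.

\begin{proposition}\label{detect}
Let $Z^\bullet$ be an admissible $n$-exact sequence. If $F(Z^\bullet)$ is exact, then the class $\xi\in\Ext^n_R(Z^{n+1},Z^0)$ of $Z^\bullet$ is zero.
\end{proposition}

\begin{proof}
Put $H=\Hom_R(Z^{n+1},Z^0)$, and suppose that $\xi\neq0$. Since $n=d-1$, Lemma \ref{compare} shows that $\xi|_U$ is a nonzero element of $H^n(U,H_U)=H^d_\fm(H)$. By local duality, evaluation identifies $H^d_\fm(H)$ with $\Hom_R(\Hom_R(H,R),H^d_\fm(R))$. So some map $H\to R$ sends $\xi|_U$ to a nonzero element of $H^d_\fm(R)=H^n(U,\CO_U)$. The trace pairing on $U$ identifies the reflexive modules $\Hom_R(H,R)$ and $\Hom_R(Z^0,Z^{n+1})$. Thus there is $g:Z^0\to Z^{n+1}$ with
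\[\tr\bigl((\xi\circ g)|_U\bigr)\neq0 .\]

The exact sequence $F(Z^\bullet)$ defines a class $\zeta\in\Ext^n_Y(F(Z^0),F(Z^{n+1}))$. Put
\[\eta=\tr\bigl(F(g)\circ\zeta\bigr)\in H^n(Y,\CO_Y).\]
On $U$, the class $F(g)\circ\zeta$ is the transpose of $\xi\circ g$, up to sign. Hence $\eta|_U\neq0$, which contradicts Proposition \ref{vanish}.
\end{proof}

\section{The finiteness theorem}\label{Finite}
We can now prove the main result. In this section $R$ is any ring as in Setup \ref{setup}.

\begin{theorem}\label{main}
Every $(d-1)$-cluster tilting subcategory $\SC$ of $\CM R$ has an additive generator.
\end{theorem}

\begin{proof}
By Proposition \ref{reduce} we may assume that $R$ is Gorenstein. Take $Y$ and $F$ as in Setup \ref{resolution}, and cover $Y$ by finitely many affine open subsets $\Spec B_\alpha$. Let $M\in\SC$ be the direct sum of $R$ and the objects that Corollary \ref{test} attaches to the algebras $B_\alpha$. We show that $\SC=\add M$.

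Let $Z^0\in\SC$. Choose a left $\add M$-approximation $Z^0\to Z^1$. Since $\omega\cong R$ is a summand of $M$, this map is injective and its cokernel $C_1$ lies in $\CM R$. For $1\leq j\leq n-1$, choose exact sequences
\[0\lrt C_j\lrt Z^{j+1}\lrt C_{j+1}\lrt0\]
whose first maps are left $\SC$-approximations. As in Lemma \ref{res}, dimension shifting gives $\Ext^i_R(C_j,\SC)=0$ for $1\leq i\leq j-1$. So $Z^{n+1}:=C_n$ lies in $\SC$, and we obtain an admissible $n$-exact sequence
\[Z^\bullet:\quad 0\lrt Z^0\lrt Z^1\lrt\cdots\lrt Z^{n+1}\lrt0 .\]
By construction $\Hom_R(Z^\bullet,M)$ is acyclic. Hence each $\Hom_R(Z^\bullet,B_\alpha)$ is acyclic, which means that $F(Z^\bullet)$ is exact. By Proposition \ref{detect}, the class $\xi$ of $Z^\bullet$ is zero.

Up to sign, $\xi$ is the image of the class of $0\to Z^0\to Z^1\to C_1\to0$ under the connecting maps
\[\Ext^1_R(C_1,Z^0)\lrt\Ext^2_R(C_2,Z^0)\lrt\cdots\lrt\Ext^n_R(C_n,Z^0).\]
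These maps are injective, since $\Ext^j_R(Z^{j+1},Z^0)=0$ for $1\leq j\leq n-1$. So $Z^0\to Z^1$ splits, and $Z^0\in\add M$.
\end{proof}

Iyama \cite[\S 5.2]{I2} proved that a module $M\in\CM R$ with $R\oplus\omega\in\add M$ is $(d-1)$-cluster tilting if and only if $\End_R(M)$ is maximal Cohen--Macaulay of global dimension $d$. In this case $\End_R(M)$ is called a noncommutative crepant resolution. We obtain the following.

\begin{corollary}
The $(d-1)$-cluster tilting subcategories of $\CM R$ are exactly the subcategories $\add M$ such that $M\in\CM R$, $R\oplus\omega\in\add M$, and $\End_R(M)$ is a noncommutative crepant resolution of $R$.
\end{corollary}

\begin{corollary}\label{gor}
Let $R$ be Gorenstein, and let $m>(d-1)/2$ be an integer. Then every $m$-cluster tilting subcategory of $\CM R$ has an additive generator. For $d=3$ and $d=4$ this covers all $m\geq2$.
\end{corollary}

\begin{proof}
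We may assume that $R$ is not regular. Then the stable category $\underline{\CM}\,R$ is nonzero, and it has Serre functor $[d-1]$ by \cite{Au2}. The image in it of an $m$-cluster tilting subcategory is nonzero and is stable under $[\delta]$, where $\delta=d-1-m$; see \cite[\S 3]{IY}. The hypothesis gives $|\delta|<m$. If $\delta\neq0$, this would produce a nonzero extension of degree $|\delta|$ between objects of the subcategory. So $m=d-1$, and Theorem \ref{main} applies.
\end{proof}

\begin{example}
Let $0\neq f\in(x,y)\subseteq k[[x,y]]$ be square-free, and put $R=k[[x,y,u,v]]/(uv-f)$. Kn\"orrer periodicity identifies the stable category of $R$ with that of the curve $k[[x,y]]/(f)$. So all $2$-cluster tilting subcategories over either ring are finite. By the classification of cluster tilting objects in \cite{BIKR}, such a subcategory exists if and only if no irreducible factor of $f$ lies in $(x,y)^2$.
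\end{example}

We close with an application to ideal approximation theory \cite{FGHT,AS}. As in \cite{AS}, an \emph{$n$-ideal cotorsion pair} in $\SC$ is a pair $(\SI,\SJ)$ of ideals with $\SI={}^\perp\SJ$ and $\SJ=\SI^\perp$. Here morphisms $i$ and $j$ are orthogonal if $\Ext^n_R(i,j)=0$. A \emph{special $\SI$-precover} is a morphism in $\SI$ that is the last map of an $n$-pushout of an admissible $n$-exact sequence along a morphism in $\SJ$. Special $\SJ$-preenvelopes are defined dually. The pair is \emph{complete} if every object has both. The higher Salce's Lemma of \cite{AS} gives conditions under which one half of completeness implies the other. In our setting both halves always hold.

\begin{corollary}
Every $n$-ideal cotorsion pair $(\SI,\SJ)$ in $\SC$ is complete.
\end{corollary}

\begin{proof}
We follow the pushout argument of \cite{FGHT}. Write $\SC=\add M$ and let $X\in\SC$. Starting from a free cover of $X$ and using Lemma \ref{res}, choose an admissible $n$-exact sequence
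\[\eta:\quad 0\lrt K\lrt P^1\lrt\cdots\lrt P^n\lrt X\lrt0\]
with $P^n$ free. For $Z\in\SC$ we have $\Ext^s_R(P^s,Z)=0$ for $1\leq s\leq n$. So every class in $\Ext^n_R(X,Z)$ has the form $u_*\eta$ for some $u:K\to Z$.

The $R$-module $\SJ(K,M)$ is finitely generated, so $K$ has a $\SJ$-preenvelope $j$. Let $i$ be the last map of the $n$-pushout $j_*\eta$. Then $i^*j_*\eta=0$. For $v:Z\to Z'$ in $\SJ$ we can write $vu=wj$, and hence
\[\Ext^n_R(i,v)(u_*\eta)=w_*i^*j_*\eta=0 .\]
Thus $i\in{}^\perp\SJ=\SI$, and $i$ is a special $\SI$-precover of $X$. Special $\SJ$-preenvelopes are constructed dually, with $\omega$ in place of $R$.
\end{proof}

\end{document}
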